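# The Lieb–Schultz–Mattis theorem in two dimensions without continuous symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider half-odd-integer spins on an $L\times M$ torus with $M$ odd and $M\le L^{9/8}$. We prove that every bounded finite-range Hamiltonian invariant under translation, and under either $\mathbb Z_2\times\mathbb Z_2$ or time reversal, has gap $O(1/\log\log L)$. The same holds for any on-site symmetry that acts projectively on a column. As in Ogata and Tasaki's proof for chains, the split property lets a translation-invariant state absorb one extra unit cell. We prove a finite-volume form of this principle, and derive the required two-dimensional split property from the spectral gap alone.

## 1. Introduction

### Setting

Let $\Lambda=\mathbb Z_L\times\Lambda_\perp$ be a $\nu$-dimensional discrete torus with the sup metric. Assume $L\ge3$, and put $M=|\Lambda_\perp|$ and $N=LM$. The sets $\{i\}\times\Lambda_\perp$ are *columns*. Each site carries $\mathbb C^q$, $q\ge2$, and

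$$H=\sum_{x\in\Lambda}h_x,\qquad h_x=h_x^*,\qquad \|h_x\|\le1,$$

with $h_x$ supported in the ball of radius $R$ about $x$. Let $\operatorname{gap}(H)$ be the difference of the two lowest eigenvalues, counted with multiplicity.

Let a group act on the Hilbert space of one column by unitary or antiunitary operators with $U(g)U(g')=\alpha(g,g')U(gg')$. Call $H$ *anomalous* if:

- $H$ commutes with translation by one column and with every $U(g)^{\otimes L}$;
- the phases $\alpha$ cannot be removed by rephasing the $U(g)$.

The basic examples have half-odd-integer spins, $M$ odd, and either time reversal or the $\pi$ rotations about three orthogonal axes. One of them is the spin-$\frac12$ XYZ model on the $(M+1)\times M$ torus.

### Previous results

With a continuous symmetry, the theorem of Lieb, Schultz and Mattis [1] was extended to higher dimensions by Hastings [2] and Nachtergaele–Sims [3]. Their proofs insert a $U(1)$ flux.

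For discrete symmetries the statement was predicted by Chen–Gu–Wen [4] for chains and argued by Watanabe–Po–Vishwanath–Zaletel [5] in higher dimensions. Ogata and Tasaki [6], building on work of Matsui, proved it for infinite chains; see [7, 8] for generalizations. These results cover infinite cylinders of fixed circumference [9], but give no bound for a torus with comparable sides.

The higher-dimensional argument of Yao and Oshikawa [10] assumes that the gap survives a twist of the boundary condition. The 2026 review [11] describes this assumption as unproven for discrete symmetries. I know of no earlier proof of the two-dimensional theorem.

The closest analytic work is OpenAI's two-dimensional area law [12]. It includes superpolynomially small bounds on mutual information across collars of sublinear width in planar domains, at fixed gap.

### New results

**Theorem 1.** *There are $C,c>0$, depending only on $q,R,\nu$, such that every anomalous $H$ satisfies the following.*

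*(a) If $\nu=2$ and $M\le L^{9/8}$, then $\operatorname{gap}(H)\le C/\log\log L$.*

*(b) In every dimension, $\operatorname{gap}(H)\le C\,(M^{7/4}/L)^c\log N$.*

Part (a) is the discrete-symmetry counterpart of Hastings' theorem in two dimensions. Part (b) gives, in particular, a polynomial finite-size bound for the chains of [6]. I do not expect the rates to be optimal. Tori with comparable sides in dimension $\nu\ge3$ are not covered.

The proof has two ingredients. Write $\rho_Z$ for the marginal of a vector $\psi$ on $Z$.

**Theorem 2 (inserting a column).** *There is an absolute constant $c>0$ with the following property. Let $\dim\mathcal K\ge2$ be finite, $L\ge10$ and $\ell=\lfloor L/10\rfloor$. Let $\psi\in\mathcal K^{\otimes L}$ be a unit vector, invariant up to a phase under the cyclic shift. Suppose that*

$$\|\rho_{AA'}-\rho_A\otimes\rho_{A'}\|_1\le\delta:=c\,(L\log\dim\mathcal K)^{-2}$$

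*for all arcs $A,A'$ separated on each side by at least $\ell$ columns. Then there is a unit vector $\psi^+\in\mathcal K^{\otimes(L+1)}$ such that, for every unitary or antiunitary $U$ on $\mathcal K$,*

$$U^{\otimes L}\psi\in\mathbb C\psi\quad\Longrightarrow\quad U^{\otimes(L+1)}\psi^+\in\mathbb C\psi^+.$$

When $H$ has a unique ground state $\psi$, put

$$\gamma=\min\{1,\operatorname{gap}(H)\},\qquad \kappa=\gamma^{-1}\log N.$$

Let $Z^{+t}$ be the set of sites within distance $t$ of $Z$. A *rectangle* is a product of two cyclic intervals, which may be whole circles. Its *size* is its longer side.

**Theorem 3 (split property).** *Let $\nu=2$ and $\varepsilon>0$. There are $C,c>0$, depending only on $q,R,\varepsilon$, such that the following holds for every $H$ with a unique ground state. If $A$ is a rectangle of size at most $r$, $\ell\ge\kappa^{\exp(C/\gamma)}r^{7/8+\varepsilon}$ and $A'=\Lambda\setminus A^{+\ell}$, then*

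$$\|\rho_{AA'}-\rho_A\otimes\rho_{A'}\|_1\le e^{-c\gamma\ell}.$$

No result of [12] is assumed, but the proof of Theorem 3 borrows several ideas from it. These are entropy weights on symmetric tensor powers, projection onto an auxiliary entangled pair, nested contours, and the plan of improving an entropy exponent and then amplifying.

The new mechanism, in Section 6, is an analytic family of boosts. For real parameters the dynamics has a horizon that almost no information crosses. For complex parameters the same dynamics damps excitations by $\exp(-w^2/\kappa^C)$, while the horizon moves only a distance $w$.

## 2. Conventions and standard tools

Constants $C,c>0$ depend only on $q,R,\nu$, and on $\varepsilon$ where it appears. They never depend on $\gamma$.

The gap is always at most $C$. Indeed, cyclically shifting the eigenbasis of a one-site marginal of a ground state produces an orthogonal state at bounded energy cost. So it suffices to bound $\gamma$ in Theorem 1, and we may assume throughout that $N$ exceeds a large constant.

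Entropies $S(Z)$ and mutual informations $I(Z:Z')$ refer to $\psi$ unless a subscript names another state. We use strong subadditivity, Uhlmann's theorem, the Löwner–Heinz inequality, and the following facts.

**Continuity** [13]. Suppose two states on $AB$ are at trace distance $\delta$, and their $A$-marginals are supported in a common subspace of dimension $d$. Then their values of $S(A)$, and of $I(A:B)$, differ by at most $C\delta\log d+C\sqrt\delta$.

**Operator weak monotonicity** [14, Lemma 1]. Any positive definite states $\rho_{AB}$ and $\sigma_{BD}$ satisfy

$$\rho_A^{-1}\otimes\sigma_{BD}\le\rho_{AB}^{-1}\otimes\sigma_D.\tag{1}$$

**Lieb–Robinson bound** [15]. Let $O$ be supported in $Z$, and let $H_{Z,r}$ be the sum of the terms supported in $Z^{+r}$. The time-$t$ evolutions of $O$ under $H$ and under $H_{Z,r}$ differ in norm by at most $CN\|O\|e^{C|t|-cr}$.

## 3. Proof of Theorem 2

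In [6], the split property makes the half-chain algebra a type I factor $B(\mathcal H)$. The Cuntz operators then form a unitary $\mathbb C^q\otimes\mathcal H\to\mathcal H$ that absorbs one site. The channel $\Phi$ below is a finite-volume substitute. The use of strong subadditivity to determine a state from its marginals is in the spirit of [16].

Let $\rho_n$ be the marginal on $n$ consecutive columns, and $s(n)$ its entropy. The function $s$ is concave and $s(n)=s(L-n)$. It is therefore nondecreasing for $n\le L/2$.

**Construction.** Divide the ring into consecutive arcs $A_1,B,A_2,D$ with $|B|=\ell$, $|D|=\ell+1$ and $|A_i|\ge2\ell$. Divide a second copy into $A_1,B',A_2,D'$, with the same $|A_i|$ but with $|B'|=\ell+1$ and $|D'|=\ell$.

In both copies the marginal on $A_1A_2$ is within $\delta$ of $\rho_{|A_1|}\otimes\rho_{|A_2|}$. By Uhlmann's theorem, a unitary $V$ from $BD$ to $B'D'$ maps the first copy of $\psi$ to within $C\sqrt\delta$ of the second. Define a channel from $B$ to $B'$ by

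$$\Phi(\cdot)=\operatorname{Tr}_{D'}V(\,\cdot\otimes\rho_D)V^*.$$

Applying $\Phi$ to $\psi$ gives a state $\sigma$ on the ring $A_1B'A_2D$ of $L+1$ columns.

Let $D^+$ be $D$ enlarged by $\ell$ columns on each side, and let $A_i^-=A_i\setminus D^+$. The new ring is covered by the arcs $Z_1=A_2DA_1$ and $Z_2=A_1^-B'A_2^-$. We claim that

$$\sigma_{Z_1}=\rho_{L-\ell},\qquad\|\sigma_{Z_2}-\rho_{L-3\ell}\|_1\le C\sqrt\delta.\tag{2}$$

The first identity holds because $\Phi$ does not act on $Z_1$. For the second, the hypothesis lets us replace $\rho_{A_1^-BA_2^-}\otimes\rho_D$ by $\rho_{A_1^-BA_2^-D}$ at cost $\delta$. Then use the defining property of $V$.

**Every state satisfying (2) is nearly pure.** On $Z_1\cap Z_2=A_1^-A_2^-$ such a state agrees with $\psi$, so its entropy there is $S(BD^+)$. The arcs $B$ and $D^+$ are separated by at least $\ell$ columns on each side. Strong subadditivity and continuity give

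$$S(\sigma)\le s(L-\ell)+s(L-3\ell)-s(\ell)-s(3\ell+1)+\eta,$$

where $\eta=C\sqrt\delta\,L\log\dim\mathcal K+C\delta^{1/4}$. The right side equals $s(3\ell)-s(3\ell+1)+\eta\le\eta$. For small $c$ this is less than $\log2$, so $\sigma$ has an eigenvalue greater than $1/2$.

**Symmetry.** The states satisfying (2) form a nonempty compact convex set. If $U^{\otimes L}\psi\in\mathbb C\psi$, each $\rho_n$ is invariant under $U^{\otimes n}$, so this set is invariant under $U^{\otimes(L+1)}$. Its unique element of least Hilbert–Schmidt norm is therefore invariant under all such $U^{\otimes(L+1)}$. The top eigenvalue of that element exceeds $1/2$ and is thus simple. Take $\psi^+$ to be its eigenvector. ∎

## 4. Three consequences of the gap

In Sections 4–7, $H$ has a unique ground state $\psi$, and no symmetry is assumed. Subtract constants so that $\langle\psi,h_x\psi\rangle=0$ and $\|h_x\|\le2$. Then $H\psi=0$ and $H\ge\gamma(1-|\psi\rangle\langle\psi|)$. A term *crosses* $Z$ if its supporting ball meets both $Z$ and its complement.

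The first consequence is the standard spectral filter [17, 18]. Let $O=O^*$ be supported in $Z$, with $\|O\|\le2$. Let $t$ be a centered Gaussian of variance $r/\gamma$, and put

$$O^{[r]}=\mathbb E_t\,e^{itH_{Z,r}}Oe^{-itH_{Z,r}}.$$

This operator is supported in $Z^{+r}$. Using the Lieb–Robinson bound for $|t|\le cr$ and the Gaussian tail elsewhere gives

$$\|O^{[r]}-\mathbb E_t\,e^{itH}Oe^{-itH}\|\le CNe^{-c\gamma r}.\tag{3}$$

Since $\mathbb E_te^{itH}=e^{-rH^2/2\gamma}$, it follows that

$$\|(O^{[r]}-\langle\psi,O\psi\rangle)\psi\|\le CNe^{-c\gamma r}.\tag{4}$$

**Lemma 4 (amplification).** *Let $m>2R$ be an integer, and put $X=A^{+m}$, $Y=\Lambda\setminus A^{+2m}$ and $A'=\Lambda\setminus A^{+3m}$. Then*

$$\|\rho_{AA'}-\rho_A\otimes\rho_{A'}\|_1\le CN\exp\big(\tfrac12I(X:Y)-c\gamma m\big).$$

*Proof.* Put $\rho=\rho_{XY}$ and $\sigma=\rho_X\otimes\rho_Y$. Let $O=O^*$ be a contraction on $AA'$, with expectations $o$ in $\rho$ and $o'$ in $\sigma$. The operator $O^{[m]}$ is supported in $XY$, and (4) reads $\|(O^{[m]}-o)\rho^{1/2}\|_2\le CNe^{-c\gamma m}$.

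Conjugate $H\otimes1+1\otimes H$ by the swap of the two copies of $X$. The result is a finite-range Hamiltonian with the same gap. Its ground state has marginal $\sigma$ on the first copy of $XY$. Its terms supported in $XY$ are unchanged, because none meets both $X$ and $Y$. So the filter of $O\otimes1$ for this Hamiltonian is $O^{[m]}\otimes1$, and (4) gives $\|(O^{[m]}-o')\sigma^{1/2}\|_2\le CNe^{-c\gamma m}$.

By Hölder's inequality, $|o-o'|\operatorname{Tr}\rho^{1/2}\sigma^{1/2}\le CNe^{-c\gamma m}$. By Jensen's inequality, $\operatorname{Tr}\rho^{1/2}\sigma^{1/2}\ge e^{-I(X:Y)/2}$. ∎

Call a projection $\Pi$ on a region *typical* if $\|(1-\Pi)\psi\|\le N^{-2}$. The next lemma is from [12]; see also [19]. We include a proof to record its dependence on the gap.

**Lemma 5.** *If at most $J$ terms cross $Z$, where $J\ge1$, then $Z$ has a typical projection with $\log\operatorname{rank}\Pi\le S(Z)+C\kappa\sqrt J$.*

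*Proof.* Take a Schmidt decomposition $\psi=\sum_i\sqrt{p_i}\,|ii\rangle$ with $p_i>0$, and put $H_{ij}=\langle ii|H|jj\rangle$. For $i\ne j$ only crossing terms contribute. Each is a sum of at most $C$ bounded product operators, so Cauchy–Schwarz gives $\sum_{j\ne i}|H_{ij}|\le CJ$.

For $0<u\le1/4$, put $f_i=p_i^{-u/2}$, $\phi=\sum_if_i\sqrt{p_i}\,|ii\rangle$ and $\zeta(u)=\sum_ip_i^{1-u}$. Since $H\psi=0$,

$$\langle\phi,H\phi\rangle=-\tfrac12\sum_{i,j}(f_i-f_j)^2\sqrt{p_ip_j}\,H_{ij}.$$

If $x=\log(p_i/p_j)\ge0$, then

$$(f_i-f_j)^2\sqrt{p_ip_j}=p_i^{1-u}(e^{ux/2}-1)^2e^{-x/2}\le Cu^2p_i^{1-u}.$$

The gap therefore gives $\gamma(\zeta(u)-\zeta(u/2)^2)\le Cu^2J\zeta(u)$. For $u\le u_0=c\sqrt{\gamma/J}$, this implies $\log\zeta(u)\le2\log\zeta(u/2)+Cu^2J/\gamma$. Iterating gives $\log\zeta(u_0)\le u_0S(Z)+C$.

By Markov's inequality, the $p_i$ below $e^{-S(Z)-t}$ have total weight at most $Ce^{-u_0t}$. Take $t=Cu_0^{-1}\log N$ and project onto the remaining Schmidt vectors. ∎

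## 5. Entropy weights on many copies

Fix a finite system, possibly including ancillas, and let the number $k$ of copies tend to infinity. The symbol $p(k)$ denotes a polynomially bounded factor that may depend on the system. Write $A^{(k)}=\sum_{i=1}^kA_i$, where $A_i$ acts on copy $i$. Operator norms on $k$ copies are taken on the symmetric subspace $\mathrm{Sym}^k$.

For a subsystem $Z$, let $\omega_Z=\int\sigma^{\otimes k}d\sigma$, with normalized Lebesgue measure on the density matrices of $Z$. This universal state satisfies [20]

$$\sigma\le p(k)\,\omega_Z\quad\text{for every permutation-invariant state }\sigma\text{ on }Z^{\otimes k}.\tag{5}$$

In particular it is positive definite. By Schur–Weyl duality, $\omega_Z$ is a central element of the algebra generated by permutations of the copies of $Z$. It therefore preserves $\mathrm{Sym}^k$, and on that space:

- $\omega_Z$ commutes with $A^{(k)}$ and $A^{\otimes k}$ if $A$ is supported in $Z$ or in its complement;
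- $\omega_Z$ and $\omega_{Z'}$ commute if $Z,Z'$ are nested, are disjoint, or cover the system.

For the last case, note that on $\mathrm{Sym}^k$ a permutation of the copies of $Z$ equals the inverse permutation of the copies of its complement.

For a unit vector $v\in\mathrm{Sym}^k$, define a probability measure on one-copy unit vectors by

$$d\mu_v(\phi)=\dim(\mathrm{Sym}^k)\,|\langle\phi^{\otimes k},v\rangle|^2d\phi,$$

where $d\phi$ is normalized Haar measure.

**Lemma 6.** *(i) For each $\delta>0$, in the state $\phi^{\otimes k}$ the observable $-k^{-1}\log\omega_Z$ is within $\delta$ of $S_\phi(Z)$, except with probability exponentially small in $k$, uniformly in $\phi$.*

*(ii) Uniformly in $v$, for fixed $Z$ and $A=A^*$,*

$$-\tfrac1k\langle v,\log\omega_Z\,v\rangle=\int S_\phi(Z)\,d\mu_v+o(1),\qquad\tfrac1k\langle v,A^{(k)}v\rangle=\int\langle\phi,A\phi\rangle\,d\mu_v+o(1).$$

*Proof.* (i) Let $\sigma$ be the marginal of $\phi$ on $Z$. The operators $\sigma^{\otimes k}$ and $\omega_Z$ commute, and $\omega_Z\ge\sigma^{\otimes k}/p(k)$. Since $\operatorname{Tr}\omega_Z=1$, the event $\omega_Z\ge e^{\delta k/2}\sigma^{\otimes k}$ has probability at most $e^{-\delta k/2}$.

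Finally, $-\log\sigma^{\otimes k}$ is a sum of independent nonnegative variables of mean $S_\phi(Z)$. Their exponential moments of order $1/2$ are at most $\sqrt{\dim Z}$, so Bernstein's inequality applies uniformly.

(ii) Let $O_k$ be either normalized observable and $F(\phi)$ the corresponding integrand. Both are uniformly bounded. The map $v\mapsto\dim(\mathrm{Sym}^k)^{1/2}\langle\phi^{\otimes k},v\rangle$ is an isometry into $L^2(d\phi)$, and $\dim\mathrm{Sym}^k\le p(k)$.

By (i), or by Hoeffding's inequality, this map sends unit vectors in the spectral subspace $O_k\le t$ to functions that are exponentially small on $\{F\ge t+\delta\}$. Hence

$$\mu_v(F\ge t+\delta)\le\langle v,\mathbf 1(O_k>t)v\rangle+o(1),$$

uniformly in $t$. The same holds for $-O_k$ and $-F$. Integrate over $t$ and let $\delta\to0$. ∎

For a partition $(P,B,F)$ of the system, put

$$\mathsf g(P,B,F)=\omega_P^{-1}\omega_B\,\omega_F^{-1}.$$

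By Lemma 6, $k^{-1}\log\mathsf g$ measures $I_\phi(P:F)$.

**Lemma 7.** *If $(P',B',F')$ is a partition with $P'\subset P$ and $F'\subset F$, then $\mathsf g(P',B',F')\le p(k)\,\mathsf g(P,B,F)$.*

*Proof.* Let $Z=P\setminus P'$. Apply (1) to $\omega_{P'Z}$ and $\omega_{ZB}$, and bound their marginals on $P'$ and $B$ by (5). This gives $\omega_{P'}^{-1}\omega_{ZB}\le p(k)\,\omega_P^{-1}\omega_B$. Repeat for $F$. ∎

**Lemma 8.** *Let $P,B$ be disjoint, and let $G$ be either $\omega_P^{-1}$ or $\omega_P^{-1}\omega_B$. For large $k$, every $A$ supported on at most $s$ sites of $P\cup B$ satisfies*

$$\|G^zA^{(k)}G^{-z}\|\le3k\,q^{4s|\operatorname{Re}z|}\|A\|\qquad(|\operatorname{Re}z|\le\tfrac12).$$

*Proof.* Let $D$ be a contraction on a subsystem $Z$ of dimension $d$. Put $\Omega=\{\sigma\ge0:\operatorname{Tr}\sigma\le1\}$, so that $\omega_Z$ is proportional to $\int_\Omega\sigma^{\otimes k}d\sigma$.

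The real-linear map $\mathcal T\sigma=\sigma+D^*\sigma D/k$ sends $\Omega$ into $(1+1/k)\Omega$, and $|\det\mathcal T|\ge(1-1/k)^{d^2}$. Expanding the tensor power gives $(\mathcal T\sigma)^{\otimes k}\ge k^{-1}\sum_iD_i^*\sigma^{\otimes k}D_i$. A change of variables yields, for large $k$,

$$k^{-1}\sum_iD_i^*\omega_ZD_i\le(1-1/k)^{-d^2}(1+1/k)^{k+d^2}\omega_Z\le3\omega_Z.$$

By permutation symmetry, $\|\omega_Z^{1/2}D_i\omega_Z^{-1/2}v\|\le\sqrt3\|v\|$ for every $v\in\mathrm{Sym}^k$.

Now take contractions $D$ on $P$ and $D'$ on $B$, and unit vectors $v,v'\in\mathrm{Sym}^k$. Then

$$|\langle v,G^{1/2}D_iD_i'G^{-1/2}v'\rangle|\le\|\omega_P^{1/2}D_i^*\omega_P^{-1/2}v\|\,\|\omega_B^{1/2}D_i'\omega_B^{-1/2}v'\|\le3,$$

where the factors $\omega_B$ are omitted if $G=\omega_P^{-1}$. Expanding $A$ in at most $q^{2s}$ matrix units on $P$ proves the lemma for $\operatorname{Re}z=1/2$. For $\operatorname{Re}z=0$ it is immediate. The three-lines theorem and taking adjoints give the other cases. ∎

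## 6. Mutual information across a collar

This section works in every dimension.

**Proposition 9.** *Let $m\ge1$ be an integer, $Y=\Lambda\setminus X^{+m}$ and $\Sigma\ge\log N$. Suppose each $X^{+t}$, $0\le t\le m$, has a typical projection of rank at most $e^\Sigma$. Then*

$$I(X:Y)\le\kappa^C\,\Sigma^{7/6}m^{-1/3}+C.$$

*Proof.* We may assume that $X,Y$ are nonempty, so $m<N$, and that $\Sigma\le N\log q$. By continuity, $S(X^{+t})\le2\Sigma$. It suffices to show, for a suitable constant $C_1$ and every integer $W\ge1$, that

$$m\ge\kappa^{C_1}W^3\sqrt\Sigma\quad\Longrightarrow\quad I(X:Y)\le C\Sigma/W+C.\tag{6}$$

Indeed, take the largest admissible $W$, or use $I(X:Y)\le4\Sigma$ if there is none.

### Step 1. Parameters and weights

Put $\tilde h_x=h_x^{[r]}+N^{-10}$ with $r=\lceil C\kappa\rceil$. This term is supported within distance $r_0=R+r$ of $x$. For large enough $C$, (3) and (4) give

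$$\|\tilde h_x\|\le3,\qquad\|\tilde h_x\psi\|\le2N^{-10},\qquad\tilde H:=\sum_x\tilde h_x\ge H.\tag{7}$$

Set

$$\beta=(4r_0+1)^\nu,\quad n_0=\lceil10\log_2N\rceil,\quad b=(4n_0+2)r_0,\quad\tau=\frac1{12b\beta},\quad a=\frac{\log2}{4\beta\log q}.$$

Each of $b$, $1/\tau$ and $1/a$ is at most $\kappa^C$. We can therefore choose an integer $w$ with $4b\le w\le\kappa^CW\sqrt\Sigma$ such that

$$n:=\lfloor w/b\rfloor,\qquad\lambda:=\gamma\tau nw-1\ge5W^2\Sigma.\tag{8}$$

Let $K=\lceil W/a\rceil$ and $\ell=(3W+2)w$. Fix $C_1$ so that the hypothesis of (6) implies $2K\ell\le m$.

Put $d(x)=\operatorname{dist}(x,X)$ and $t_j=(2j-1)\ell$ for $1\le j\le K$. For real $u\in[w,\ell-w]$ define $K$ partitions of $\Lambda$:

$$P_j(u)=\{d<t_j-u\},\quad B_j(u)=\{|d-t_j|\le u\},\quad F_j(u)=\{d>t_j+u\}.$$

Always $X\subset P_j(u)$ and $Y\subset F_j(u)$. Call the numbers $t_j\pm u$ the *cuts*. They are at least $2w$ apart.

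The function $\mathcal I(u)=\sum_jI(P_j(u):F_j(u))$ is nonincreasing and lies in $[0,4K\Sigma]$. So there is $u_0\in\{w,4w,\dots,(3W-2)w\}$ such that, with $u_1=u_0+3w$,

$$\mathcal I(u_0)-\mathcal I(u_1)\le4K\Sigma/W.\tag{9}$$

Let $\Pi_X$ be the typical projection on $X$. Adjoin ancillas $E,E'$, each of dimension $\operatorname{rank}\Pi_X$, and define

$$G_u=\prod_{j=1}^K\mathsf g\big(P_j(u)E,\;B_j(u),\;F_j(u)E'\big).$$

Factors with different $j$ commute, even at different values of $u$. Since $2a\le1$, Lemma 7 and Löwner–Heinz give

$$\|G_{u'}^aG_u^{-a}\|\le p(k)\qquad(u\le u').\tag{10}$$

### Step 2. A boost barely increases the weight

Let $f(x)=\min_j|d(x)-t_j|$, and define the boost generator

$$\Theta(z)=\sum_x(f(x)-z)\,\tilde h_x.$$

For $z=u$, its coefficients vanish at the cuts. We claim that, for $w\le u\le\ell-w-b$,

$$\big\|G_{u+b}^a\,(e^{i\tau\Theta(u)})^{\otimes k}\,G_u^{-a}\big\|\le p(k)\,e^{k/N}.\tag{11}$$

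Write $\Theta(u)=\Theta_{\rm in}+\Theta_{\rm out}$, where $\Theta_{\rm in}$ contains the terms with $|f(x)-u|\le b/2$. Each of these is supported in some $B_j(u+b)$, so $\Theta_{\rm in}^{(k)}$ commutes with $G_{u+b}$. We have $e^{it\Theta(u)}=e^{it\Theta_{\rm in}}V(t)$, where

$$V'(t)=i\,e^{-it\Theta_{\rm in}}\Theta_{\rm out}e^{it\Theta_{\rm in}}\,V(t).$$

By (10), it remains to show $\|G_u^aV(\tau)^{\otimes k}G_u^{-a}\|\le e^{k/N}$.

For each $\tilde h_x$ occurring in $\Theta_{\rm out}$, expand $e^{-it\Theta_{\rm in}}\tilde h_xe^{it\Theta_{\rm in}}$ in nested commutators with individual terms of $\Theta_{\rm in}$. In a nonzero commutator, each new center lies within $2r_0$ of an earlier one. At order $s$ there are thus at most $s!\beta^s$ commutators, each of norm at most $3(3b)^s$. Including the coefficient $t^s/s!$, their norms sum to at most $3\cdot4^{-s}$ for $0\le t\le\tau$. Each is supported on at most $(s+1)\beta$ sites, all within $(2s+1)r_0$ of $x$.

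*Orders $s\le n_0$.* The support lies within $b/2$ of $x$, while $d(x)$ is more than $b/2$ from every cut. So the support lies in one part of each partition. These orders contribute a self-adjoint generator whose $k$-copy sum commutes with $G_u$.

*Orders $s>n_0$.* Because the cuts are far apart, all terms of $\Theta_{\rm in}$ in one commutator lie near the same cut. On the support, $d$ stays within $b$ of that cut. Only the two factors of $G_u$ adjacent to this cut can fail to commute with the $k$-copy sum, so Lemma 8 applies. As $q^{4a\beta}=2$, the order-$s$ contribution, summed over copies and conjugated by $G_u^a$, has norm at most

$$3k\,2^{s+1}\cdot3\cdot4^{-s}=18k\,2^{-s}.$$

Sum over $s>n_0$ and over $x$, using $|f(x)-u|\le N$. The conjugated generator is self-adjoint up to an error of norm at most $18kN^{-8}\le k/N$. Grönwall's inequality proves (11).

### Step 3. Continuation to a complex horizon

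Define

$$T(z)=e^{i\tau\Theta(z+(n-1)b)}\cdots e^{i\tau\Theta(z+b)}e^{i\tau\Theta(z)}.$$

The Hermitian part of $i\Theta(z)$ is $(\operatorname{Im}z)\tilde H$. Thus $T(z)$ is unitary on the real axis and a contraction below it. For $u\in[u_0,u_0+2w]$, (10), (11) and $n\le N$ give

$$\|G_{u_1}^aT(u)^{\otimes k}G_{u_0}^{-a}\|\le p(k)e^k.$$

Let $\theta(z)$ be holomorphic in the lower half-plane, with real part equal to $a$ times the harmonic measure of $[u_0,u_0+2w]$. For fixed $k$, the function

$$z\mapsto G_{u_1}^{\theta(z)}\,T(z)^{\otimes k}\,G_{u_0}^{-\theta(z)}$$

is bounded and holomorphic. Its boundary norm is at most $p(k)e^k$ inside the interval and equals $1$ outside it. At $z_0=u_0+w-iw$ we have $\operatorname{Re}\theta=a/2$. Writing $T=T(z_0)$, the maximum principle for bounded holomorphic functions gives

$$\|G_{u_1}^{a/2}\,T^{\otimes k}\,G_{u_0}^{-a/2}\|\le p(k)e^k.\tag{12}$$

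Next we show that $T$ is nearly of rank one. Let $s_1\ge s_2$ be its largest singular values. By (7) and telescoping, $\|T\psi-\psi\|\le N^{-5}$, so $s_1\ge1/2$.

On the exterior square of the one-copy Hilbert space, $\tilde H\otimes1+1\otimes\tilde H\ge\gamma$. Each of the $n$ factors of $T$ therefore has norm at most $e^{-\gamma\tau w}$ there. Hence $s_1s_2\le e^{-\gamma\tau nw}$, and (8) gives

$$s_2\le e^{-\lambda}\le N^{-5}.$$

Let $\psi_1,\psi_2$ be the top singular vectors, with $T^*\psi_1=s_1\psi_2$. Then $|\langle\psi,\psi_1\rangle\langle\psi_2,\psi\rangle|\ge1-2N^{-5}$. So both vectors are within $N^{-2}$ of $\psi$, up to phases. With $O=1-|\psi_1\rangle\langle\psi_1|$, we also have

$$\|e^{\lambda O}T\|\le1.\tag{13}$$

### Step 4. A test vector with less mutual information

Let $\Gamma_{EE'}$ be maximally entangled. Let $\Gamma_{XE}$ be maximally entangled between the range of $\Pi_X$ and $E$, and put $Q=|\Gamma_{XE}\rangle\langle\Gamma_{XE}|$. The teleportation identity gives

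$$Q(\psi_2\otimes\Gamma_{EE'})=\eta\chi,\qquad\chi=\Gamma_{XE}\otimes\psi',\qquad\eta=\frac{\|\Pi_X\psi_2\|}{\operatorname{rank}\Pi_X}\ge\tfrac12e^{-\Sigma}.$$

Here $\psi'$ is the normalized vector $\Pi_X\psi_2$, with $X$ relabeled as $E'$. Its entropies agree with those of $\psi$ up to $O(1)$. For each partition $(P,B,F)$ at level $u_0$, purity gives

$$\begin{aligned}I_\chi(PE:FE')&=S(P\setminus X)+S(FX)-S(B)+O(1)\\&=I(P:F)+2S(X)-I(X:BF)-I(X:F)+O(1).\end{aligned}$$

Let $\mathcal I_\chi$ be the sum of the left side over the $K$ partitions. Since $Y\subset F$,

$$\mathcal I_\chi\le\mathcal I(u_0)+K\big(2S(X)-2I(X:Y)+C\big).\tag{14}$$

The operators $G_{u_0}$ and $\omega_{E'}$ commute with each other and with $Q^{\otimes k}$. Let $\Xi$ be the projection of $\chi^{\otimes k}$ onto their joint spectral subspace

$$\log G_{u_0}\le k(\mathcal I_\chi+1),\qquad-\log\omega_{E'}\ge k(S_\chi(E')-1).$$

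Then $Q^{\otimes k}\Xi=\Xi$, and $\|\Xi\|\to1$ by Lemma 6(i). Pairing with $(\psi_1\otimes\Gamma_{EE'})^{\otimes k}$ shows that, for large $k$,

$$\|T^{\otimes k}\Xi\|\ge(s_1\eta)^k\|\Xi\|^2\ge e^{-C\Sigma k}.$$

Put $v=T^{\otimes k}\Xi/\|T^{\otimes k}\Xi\|$. Jensen's inequality, in the form $\langle v,Av\rangle\le\log\|e^Av\|$ for $A=A^*$, turns (12) and (13) into

$$\tfrac1k\langle v,\log G_{u_1}v\rangle\le\mathcal I_\chi+C\Sigma/a+o(1),\qquad\tfrac1k\langle v,O^{(k)}v\rangle\le\frac{C\Sigma}\lambda\le\frac C{W^2}.\tag{15}$$

Since $T$ does not act on $E'$, we also have

$$-\tfrac1k\langle v,\log\omega_{E'}\,v\rangle\ge S(X)-C.\tag{16}$$

### Step 5. Comparison with the ground state

Let $\phi$ be any unit vector of the system and ancillas, and put $e(\phi)=\langle\phi,O\phi\rangle$. Then $\phi$ is within trace distance $\sqrt{e(\phi)}+N^{-2}$ of $\psi\otimes\xi$, for some unit vector $\xi$ on $EE'$.

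Let $(P,B,F)$ be one of the partitions at level $u_1$, and $\Pi$ the typical projection on $P$. Apply to $P$ the channel

$$\sigma\mapsto\Pi\sigma\Pi+\operatorname{Tr}((1-\Pi)\sigma)\,\Pi/\operatorname{rank}\Pi.$$

This cannot increase $I_\phi(PE:FE')$. It changes $\psi$ by $O(N^{-2})$, and hence changes its entropies by $O(1)$. Afterwards the $PE$-marginals are supported in a subspace of dimension at most $e^{2\Sigma}$.

In $\psi\otimes\xi$, the mutual information is $I(P:F)+2S_\xi(E')$. Applying continuity to $I(PE:FE')$ after the channel, and to $S(E')$, gives

$$I_\phi(PE:FE')\ge I(P:F)+2S_\phi(E')-C\Sigma\sqrt{e(\phi)}-C.$$

Sum over the partitions and integrate against $\mu_v$. Lemma 6(ii), (16) and the second bound in (15) yield

$$\tfrac1k\langle v,\log G_{u_1}v\rangle\ge\mathcal I(u_1)+K\big(2S(X)-C\Sigma/W-C\big)-o(1).$$

Compare this with (14) and the first bound in (15), and let $k\to\infty$:

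$$2K\,I(X:Y)\le\mathcal I(u_0)-\mathcal I(u_1)+CK\Sigma/W+CK+C\Sigma/a.$$

Now (9) and $K\ge W/a$ prove (6). ∎

With $Y$ as in Proposition 9, purity gives $I(X:Y)=S(X)+S(Y)-S(X^{+m}\setminus X)$. We will use the consequence

$$S(X)\le S(X^{+m}\setminus X)+I(X:Y).\tag{17}$$

## 7. Proof of Theorem 3

Now let $\nu=2$. Proposition 9 is useful once the entropy of a rectangle is below its volume by a power. We obtain this first saving from nested contours, following the strategy of [12].

**Lemma 10.** *There is a positive integer $C_*\le e^{C/\gamma}$ such that every rectangle $X$ of size at most $r$, with $C_*r\le N$, satisfies*

$$S(X^{+C_*r})-S(X^{+C_*r}\setminus X)\le\tfrac12S(X)+C\kappa\sqrt{C_*r}.$$

*Proof.* Let $t$ range over the multiples of $2R+1$ in $[r,C_*r]$, and write $X_t=X^{+t}$. At most $Ct$ terms cross $X_t$, and each term crosses at most one $X_t$. Choose weights $a_t$ proportional to $1/t$ with $\sum_ta_t=4$. For large $C_*$,

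$$a_t\le\tfrac14,\qquad\sum_tt\,a_t^2\le C/\log C_*.$$

Put $G=\prod_t\omega_{X_t}^{-a_t}$, a product of commuting operators.

If a term $h$ crosses $X_t$, Lemma 8 bounds $F(z)=\omega_{X_t}^{-z}h^{(k)}\omega_{X_t}^z$ by $Ck$ on $|z|\le1/2$. Since $F(a_t)^*=F(-a_t)$, Cauchy's estimates show that the Hermitian part of $F(a_t)$ is within $Cka_t^2$ of $h^{(k)}$. For a suitable $C_*\le e^{C/\gamma}$, the Hermitian part of $GH^{(k)}G^{-1}$ is therefore at least $-\gamma k$. Consequently

$$\|G\,(e^{-sH})^{\otimes k}G^{-1}\|\le e^{\gamma sk}\qquad(s\ge0).\tag{18}$$

Take typical projections $\Pi_X$ on $X$ and $\Pi_t$ on $X_t\setminus X$ from Lemma 5. Order the product $\prod_t\Pi_t$ with the smallest $t$ on the left. There are at most $N$ factors, so $\|\Pi_X\prod_t\Pi_t\psi-\psi\|\le1/2$.

Decompose $\Pi_X$ into rank-one projections. For one of them, $Q$, the vector $\chi_0=Q\prod_t\Pi_t\psi$ satisfies

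$$\|\chi_0\|\le1,\qquad\eta:=|\langle\psi,\chi_0\rangle|\ge(2\operatorname{rank}\Pi_X)^{-1}.$$

The Schmidt rank of $\chi_0$ across $X_t$ is at most $\operatorname{rank}\Pi_t$. Indeed, $Q\otimes\Pi_t$ has that rank on $X_t$, and all factors to the left of $\Pi_t$ act inside $X_t$. Apply (5) to $k$ copies of the maximally mixed state on each Schmidt support. This gives

$$\|G\chi_0^{\otimes k}\|\le p(k)\prod_t(\operatorname{rank}\Pi_t)^{ka_t}.\tag{19}$$

Choose $s$ with $e^{-\gamma s}=\eta N^{-2}$, and put $\chi=e^{-sH}\chi_0$. Then $\|\chi\|\ge\eta$, and the normalized state is within trace distance $N^{-2}$ of $\psi$. By Jensen's inequality, Lemma 6(i) and continuity,

$$k^{-1}\log\|G\chi^{\otimes k}\|\ge\log\eta+\sum_ta_tS(X_t)-C-o(1).$$

Combining this with (18), (19) and Lemma 5 gives

$$\sum_ta_t\big(S(X_t)-S(X_t\setminus X)\big)\le2S(X)+C\kappa\sqrt{C_*r}.$$

The bracket is nonincreasing in $t$ by strong subadditivity, and $\sum_ta_t=4$. ∎

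Let $\mathfrak s(r)$ be the largest entropy of a rectangle of size at most $r$.

**Lemma 11.** *For every $\varepsilon>0$ and $r\ge1$, we have $\mathfrak s(r)\le\kappa^{\exp(C/\gamma)}r^{1+\varepsilon}$.*

*Proof.* Let $n=2C_*+3$, and let $Z$ be a rectangle of size at most $nr$. Cut each side into intervals of length $r$ and at most one shorter interval.

If this produces fewer than $n^2$ tiles, then $S(Z)\le(n^2-1)\mathfrak s(r)$. Otherwise the central tile $X$ satisfies $X^{+C_*r}\subset Z$, and Lemma 10 with strong subadditivity bounds $S(Z)-S(Z\setminus X)$. In both cases,

$$\mathfrak s(nr)\le(n^2-\tfrac12)\mathfrak s(r)+C\kappa\sqrt{nr}.$$

Define $\theta\in(0,1)$ by $n^{1+\theta}=n^2-\frac12$. Iteration gives

$$\mathfrak s(r)\le Ar^{1+\theta}\quad\text{for all }r,\tag{20}$$

with $\kappa\le A\le\kappa^{C/\gamma}$ and $1-\theta\ge e^{-C/\gamma}$.

We now improve any bound of the form (20) with $A\ge\kappa$ and $0<\theta<1$. Let $X$ have size at most $r$, and put $m=\lceil r^{1-(1-\theta)/4}\rceil$. The collar $X^{+m}\setminus X$ is a disjoint union of at most $Cr/m$ rectangles of size at most $m$. By Lemma 5, Proposition 9 applies with $\Sigma=CAr^{1+\theta}$. So (17) gives

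$$S(X)\le CA\,r^{1+\theta-\theta(1-\theta)/4}+\kappa^CA^{7/6}\,r^{1+\theta-(1-\theta)/12}.$$

Thus (20) also holds with $A'=A^C$ and $\theta'=\theta-\theta(1-\theta)/12$.

While $\theta>\varepsilon$, each step multiplies $1-\theta$ by at least $1+\varepsilon/12$. After at most $C/\gamma$ steps we reach $\theta\le\varepsilon$, with prefactor at most $\kappa^{\exp(C/\gamma)}$. ∎

*Proof of Theorem 3.* We may assume $\varepsilon\le1/8$. Let $m=\lfloor\ell/3\rfloor$, and take $X,Y$ as in Lemma 4. The rectangles $X^{+t}$, $0\le t\le m$, have size at most $3\ell^{1/(7/8+\varepsilon)}$. Note that

$$\frac76\cdot\frac1{7/8+\varepsilon}-\frac13<1.$$

Apply Lemma 11 with a sufficiently small excess exponent, then Lemma 5 and Proposition 9. We get

$$I(X:Y)\le\kappa^{\exp(C'/\gamma)}\ell^{1-c'},$$

where $C',c'>0$ depend only on $q,R,\varepsilon$.

If the constant in the hypothesis on $\ell$ is large enough, both this bound and $\log N$ are smaller than any prescribed constant multiple of $\gamma m$. Lemma 4 now gives the theorem, since $\Lambda\setminus A^{+\ell}\subset\Lambda\setminus A^{+3m}$. ∎

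## 8. Proof of Theorem 1

We may assume that $L$ is large and that the ground state $\psi$ is unique. Its ray is then invariant under translation and under every $U(g)^{\otimes L}$.

We first show that $\psi$ cannot satisfy the splitting hypothesis of Theorem 2. If it did, both $U(g)^{\otimes L}$ and $U(g)^{\otimes(L+1)}$ would have invariant rays. The phases by which a projective representation acts on an invariant unit vector trivialize its cocycle, also when some operators are antiunitary. So $\alpha^L$ and $\alpha^{L+1}$ would both be trivial, and hence so would $\alpha$. This contradicts the anomaly.

**(a)** An arc of columns is a rectangle of size at most $r=L^{9/8}$. Take $\varepsilon=1/100$ in Theorem 3, and note that $\frac98(\frac78+\frac1{100})<1$.

Suppose $\gamma\ge2C/\log\log L$, with $C$ the constant of that theorem. Then $\exp(C/\gamma)\le\sqrt{\log L}$, so $\kappa^{\exp(C/\gamma)}=L^{o(1)}$. For large $L$, Theorem 3 applies with $\ell=\lfloor L/10\rfloor$ and gives an error $e^{-c\gamma\ell}\le N^{-4}$.

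Since $L\log\dim\mathcal K=N\log q$, the hypothesis of Theorem 2 holds, which is impossible. Hence $\gamma<2C/\log\log L$.

**(b)** Let $\Sigma$ be the largest entropy of an arc of columns plus $C\kappa\sqrt M$. By Lemma 5, Proposition 9 applies with this $\Sigma$ to every arc and every $m$. By (17),

$$\Sigma\le2mM\log q+\kappa^C\Sigma^{7/6}m^{-1/3}+C\kappa\sqrt M.$$

Choose $m=\lceil\kappa^{C'}\sqrt\Sigma\rceil$, with $C'$ large enough that the middle term is at most $\Sigma/2$. It follows that $\Sigma\le\kappa^CM^2$.

Now apply Proposition 9 and Lemma 4 with $m=\lfloor L/30\rfloor$. For arcs separated as in Theorem 2, the splitting error is at most

$$CN\exp\big(\kappa^CM^{7/3}L^{-1/3}-c\gamma L\big).$$

This is at most $N^{-4}$ if $L\ge\kappa^{C''}M^{7/4}$, for a suitable constant $C''$. Since that is impossible, $L<\kappa^{C''}M^{7/4}$. Equivalently,

$$\gamma<(M^{7/4}/L)^{1/C''}\log N.\qquad∎$$
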